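\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\te}{\otimes}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
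\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[Prescribed moduli spaces of stable bundles]{Prescribed moduli spaces of stable bundles on complete intersection surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prescribe moduli spaces of sheaves by making a surface pass through the degeneracy loci of matrices of linear forms. For each $r\geq 5$, every complex projective scheme is an entire moduli space of semistable sheaves of rank $r$ on a smooth complete intersection surface of Picard rank one. Every finite scheme occurs in this way in each rank $r\geq 2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper we show that a moduli space of stable bundles of fixed rank on a surface of Picard rank one can be an arbitrary projective scheme. We work over $\CC$.

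Let $M_X(r,c_1,c_2)$ be the moduli scheme of Gieseker semistable sheaves on a smooth polarized surface $(X,H)$. It is irreducible and generically smooth when $c_2$ is large \cite{GiesekerLi,OGrady}. Both properties can fail for small $c_2$, even on surfaces in $\PP^3$ \cite{MestranoSimpson,CHPath}. Disconnected examples on elliptic surfaces go back to Okonek and Van de Ven \cite{OV}, and Coskun and Huizenga found disjoint unions of projective spaces on blowups of the plane \cite{CHBlowup}. Vakil asked whether moduli spaces of bundles on surfaces can be arbitrarily singular \cite{Vakil}.

Our starting point is the theorem of Coskun, Huizenga and Kopper \cite{CHK}. They consider complete intersection surfaces $X\subset\PP^n$ of Picard rank one that lie on a special hypersurface $D_1$. They prove that each connected component of the Fano scheme $F_{n-3}(D_1)$ gives a connected component of the same dimension in a moduli space $M_X(2,H,c_2)$. These components have dimension at most one. Their scheme structure and the remaining components are not determined. We also work with complete intersections of Picard rank one, polarized by the hyperplane class $H$, and we prescribe the whole moduli scheme.

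\begin{theorem*}[\ref{thm:main}]
Let $S$ be a nonempty projective scheme and let $r\geq 5$. There are a smooth complete intersection surface $X$ with $\Pic X=\ZZ H$ and an integer $c$ such that
\[
M_X(r,2H,c)\cong S.
\]
Every sheaf in this moduli space is a $\mu$-stable vector bundle.
\end{theorem*}

The rank is independent of $S$, which may be disconnected, nonreduced and of any dimension. The next theorem covers the invariants $r=2$, $c_1=H$ of \cite{CHK}.

\begin{theorem*}[\ref{thm:small}]
Let $S$ be a nonempty projective scheme, let $S_0\subset S$ be a finite set of closed points and let $r\geq 2$. There are a smooth complete intersection surface $X$ with $\Pic X=\ZZ H$ and an integer $c$ with the following properties.
\begin{enumerate}
\item The locus of vector bundles in $M_X(r,H,c)$ is isomorphic to a dense open subscheme of $S$ containing $S_0$.
\item The connected components of $M_X(r,H,c)$ are in bijection with those of $S$.
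\item If $S$ is finite, then $M_X(r,H,c)\cong S$.
\end{enumerate}
\end{theorem*}

The first theorem cannot hold for $r=2$ or $3$ unless Hartshorne's conjecture on complete intersections \cite{Hartshorne} is false (Proposition \ref{prop:obstruction}). We do not know whether it holds for $r=4$. We also give no explicit bound on the degree of $X$.

Our bundles come from matrices of linear forms on $\PP^n$. Each point of $X$ at which the matrix drops rank lowers $c_2$. We make $X$ pass through many points of two subvarieties, chosen so that the matrices degenerating along both are parameterized by $S$. To exclude all other sheaves, we extend them to $\PP^n$ and classify them there.

We encode $S$ as a linear section of a Veronese variety, as in Reineke's universality theorem for quiver Grassmannians \cite{Reineke}. The extension step is in the spirit of Lazarsfeld's work on the gonality of complete intersection curves \cite{Lazarsfeld}, and its proof counts sections in the manner of Le Potier and Simpson \cite[\S 3.3, \S 4.4]{HL}.

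\subsection*{Organization of the paper} In \S\ref{sec:prelim}, we introduce complete intersections with prescribed jets. In \S\ref{sec:extension}, we extend bundles from these surfaces to $\PP^n$, and in \S\ref{sec:steiner} we classify the sheaves that arise. We prove Theorem \ref{thm:main} in \S\ref{sec:construction}, treat small ranks in \S\ref{sec:small}, and give examples in \S\ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}
In this section, we fix notation and construct the surfaces that we will use. Throughout, $n\geq 5$ and $R$ is the homogeneous coordinate ring of $\PP^n$. The zero scheme of a set $V$ of forms is $\VV(V)$. An \emph{Artin ring} is a local Artinian $\CC$-algebra with residue field $\CC$.

\subsection*{Moduli spaces of sheaves}
For a torsion-free sheaf $F$ of rank $r$ on a smooth $m$-dimensional subvariety of $\PP^n$, put
\[
\mu(F)=\frac{c_1(F)H^{m-1}}{rH^m},\qquad \delta(F)=r\mu(F)^2-\frac{2\ch_2(F)H^{m-2}}{H^m},
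\]
where the second definition requires $m\geq2$. The number $\delta$ is invariant under twisting. On $\PP^n$ we regard $c_1$ and $\ch_2$ as numbers, and $r\delta$ is an integer. We use the following facts.
\begin{itemize}
\item (Grauert--M\"ulich \cite[Theorem 3.1.2]{HL}) If $F$ is $\mu$-semistable, then consecutive Harder--Narasimhan slopes of its restriction to a general linear curve section differ by at most $1$.
\item (Maruyama; see \cite[Theorem 4.4]{Langer}) The $\mu$-semistable reflexive sheaves on $\PP^n$ with fixed rank and slope and with $\delta$ bounded above form a bounded family.
\item (\cite[Theorem 4.5.1]{HL}) For an Artin ring $A$, the $A$-points of the moduli space supported at a stable sheaf are the isomorphism classes of its flat deformations over $A$.
\end{itemize}
A morphism of finite type schemes that is bijective on $A$-points for all Artin rings $A$ is \'etale and bijective, hence an isomorphism.

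\subsection*{General position}
\begin{lemma}\label{lem:general}
Let $Y$ be an irreducible variety, $T$ a scheme of finite type and $\Sigma\subset T\times Y$ a constructible set such that no fiber $\Sigma_t$ is dense in $Y$. If $y_1,\dots,y_N\in Y$ are general, then each $\Sigma_t$ contains at most $\dim T$ of them.
\end{lemma}
\begin{proof}
For $s>\dim T$, the $s$-fold fiber power of $\Sigma$ over $T$ has dimension less than $s\dim Y$.
\end{proof}

\subsection*{Marked surfaces}
A \emph{jet} at $p\in\PP^n$ is a subscheme with ideal $(g_1,\dots,g_{n-2})+\fm_p^7$, where the $g_j\in\fm_p$ have independent differentials. A \emph{marking} is a finite set of jets at distinct points, called the \emph{marked points}. Choose equations $g_j$ and a trivialization of $\OO(1)$ at each marked point. Let $\mathbb A$ be the affine space of tuples $f\in R_d^{n-2}$ with $f_j\equiv g_j$ modulo $\fm_p^7$ at every marked point.

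A \emph{marked surface} is $X=\VV(f)$, where $f\in\mathbb A$ is very general and $d$ is sufficiently large in terms of the marking and any other data fixed beforehand. We have $H^1(\OO_X(j))=0$ for all $j$, and $H^0(\OO_X(j))=R_j$ for $j<d$.

\begin{proposition}\label{prop:surface}
\begin{enumerate}
\item A marked surface $X$ is smooth and $\Pic X=\ZZ H$.
\item Let $(Z_t)_{t\in T}$ be a finite type family of closed subschemes of $\PP^n$ of codimension at least $3$. Every $X\cap Z_t$ has at most $\dim T$ unmarked points. Its length at each point is bounded by a constant independent of $t$, $d$ and the marking.
\end{enumerate}
\end{proposition}
\begin{proof}
A finite scheme of length at most $d+1$ imposes independent conditions on $R_d$. Hence the Taylor expansions of $f$, to bounded order at a bounded number of points, are arbitrary subject to the marking. Smoothness follows from Bertini's theorem.

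For the Picard group we use the infinitesimal argument of \cite{CGGH}. Let $\zeta$ be the union of the schemes defined by $\fm_p^7$ at the marked points, and let $\cN=\OO_X(d)^{n-2}$. Given a line bundle $L$, let
\[
\eta\in H^2(\cN^*)=H^0(\cN\te\omega_X)^*
\]
be the image of $c_1(L)\in H^1(\Omega_X)$ under the conormal sequence. Since $X$ is very general, $c_1(L)$ remains of type $(1,1)$ along every tangent vector $s\in H^0(I_\zeta(d))^{n-2}$ to $\mathbb A$. Thus $\eta$ annihilates $s\cdot H^0(\omega_X)$. For $d\gg0$, these products span the sections of $\cN\te\omega_X$ vanishing on $\zeta\cap X$. By exactness, $\eta$ also annihilates the image of $H^0(T_{\PP^n}|_X\te\omega_X)$, which for $d\gg0$ surjects onto the sections of $\cN\te\omega_X$ over $\zeta\cap X$. Hence $\eta=0$, and $c_1(L)$ comes from $H^1(\Omega_{\PP^n}|_X)=\CC H$. By the Lefschetz theorem, $X$ is simply connected and $H$ is primitive. This proves (1).

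The choice of $t$ and of $s$ unmarked points of $Z_t$ depends on at most $\dim T+s(n-3)$ parameters. Containing these points imposes $s(n-2)$ conditions on $f$, so $s\leq\dim T$.

The bound on the local lengths is an argument of Tougeron. Let $J_k$ be the bundle on $T\times\PP^n$ with fiber $(\OO_p/\fm_p^k)^{n-2}$. Let $\Sigma_k\subset J_k$ be the closed set of $(t,p,g)$ for which $\OO_{Z_t,p}/((g)+\fm_p^k)$ has length at least $k$. Outside $\Sigma_k$, Nakayama's lemma shows that $\OO_{Z_t,p}/(g)$ has length less than $k$ for every lift of $g$. In particular, $\Sigma_{k'}$ lies over $\Sigma_k$ for $k'>k$. Since $\dim Z_t<n-2$, every $g$ has a lift for which this length is finite. So for $k'\gg k$, no irreducible component of the preimage of $\Sigma_k$ lies in $\Sigma_{k'}$. Therefore $\rk J_k-\dim\Sigma_k$ tends to infinity. Choose $k$ for which it exceeds $\rk J_7$. The marking fixes at most $\rk J_7$ coefficients of $f$ at any point, so by a dimension count the expansions of a general $f$ avoid $\Sigma_k$.
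\end{proof}

\subsection*{Restricting reflexive sheaves}
Let $F$ be a reflexive sheaf on $\PP^n$. The locus $\Sing F$ where it is not locally free has codimension at least $3$. Suppose that $X\cap\Sing F$ is finite. Put $F_X=(F|_X)^{**}$ and let $\iota:F|_X\to F_X$ be the natural map. Define
\[
\lambda_p(F)=\len_p(\coker\iota)-\len_p(\ker\iota)-\sum_{i>0}(-1)^i\len_p\Tor_i(F,\OO_X)
\]
and $\lambda(F)=\sum_p\lambda_p(F)$. Additivity of the Chern character gives
\begin{equation}\label{eq:lambda}
\ch_2(F_X)=\ch_2(F)H^2+\lambda(F).
\end{equation}
In particular, $\lambda(F^*)=\lambda(F)$. Suppose that near $p$ the sheaf $F$ is the cokernel of an injective map $\phi$ of free modules. Then $\phi|_X$ is injective and $F|_X$ is torsion-free near $p$, so local duality gives
\begin{equation}\label{eq:local}
\lambda_p(F)=\len_p\coker(\phi^T|_X).
\end{equation}

\begin{lemma}\label{lem:lambda}
Fix a bounded family of reflexive sheaves on $\PP^n$. There is a constant $C$, independent of $d$ and the marking, such that for a marked surface $X$ and every $F$ in the family, $X\cap\Sing F$ has at most $C$ unmarked points and $|\lambda_p(F)|\leq C$ for all $p$.
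\end{lemma}
\begin{proof}
Parameterize the family by a flat family $\cF$ of reflexive sheaves over a finite type base. Let $\mathcal J$ be the annihilator of the cokernel of $\cF^*\te\cF\to\mathcal End(\cF)$. On each fiber it defines a scheme supported on $\Sing F$. Multiplication by a local section of $\mathcal J$ factors locally through a free module, so it kills all the modules in the definition of $\lambda_p$. The sheaves $F$ have locally free resolutions of bounded ranks, and on $X$ the kernel of a map from a bundle to a torsion-free sheaf is a bundle. Hence these modules also have a bounded number of generators. Now apply Proposition \ref{prop:surface}(2) to the schemes defined by $\mathcal J$.
\end{proof}

\section{Extending bundles to projective space}\label{sec:extension}
In this section, we show that the bundles we need to consider on a marked surface come from $\PP^n$. Put $D=d^{n-2}$ and $I=\{0,\dots,d-1\}^{n-2}$, and write $|\alpha|=\sum\alpha_j$. The first lemma is analogous to the bound by the oper polygon in \cite{JoshiPauly}.

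\begin{lemma}\label{lem:curve}
Let $Y\subset\PP^{n-1}$ be a curve cut out by $n-2$ very general forms of degree $d$, and let $\pi:Y\to\PP^1$ be given by the first two coordinates. Let $G$ be a bundle of rank $r$ on $Y$ with Harder--Narasimhan slopes $\nu_1,\dots,\nu_r$, listed with multiplicity. Write $\pi_*G=\bigoplus_l\OO(b_l)$. For every convex function $\psi$,
\[
\sum_l\psi(b_l)\leq\sum_{i=1}^r\sum_{\alpha\in I}\psi(\nu_i-|\alpha|).
\]
\end{lemma}
\begin{proof}
By the majorization inequality, it suffices to show that the Harder--Narasimhan polygon of $\pi_*G$ lies below the concave polygon with slopes $\nu_i-|\alpha|$, which has the same endpoints. The polygon of a filtered bundle lies below that of its associated graded, so we may assume that $G$ is semistable.

Fix its rank and degree. The relative moduli space over the family of smooth curves $Y$ is projective over the base, and is a good quotient of an open subset of a Quot scheme \cite[Theorem 4.3.7]{HL}. The locus in this open subset where the assertion fails is closed and invariant. Its image in the base is therefore closed, and it suffices to treat one curve.

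Take the curve $t_j^d=g_j(u_0,u_1)$, $1\leq j\leq n-2$, where $\prod g_j$ is squarefree. Let $\xi$ be a primitive $d$th root of unity. Over $Y$, the scheme $Y\times_{\PP^1}Y$ is defined by the equations $\prod_{i=0}^{d-1}(t_j'-\xi^it_j)=0$. The partial products filter its structure sheaf. The factors are the sheaves $\OO_Y(-|\alpha|)$ on the graphs of the automorphisms $\tau_\alpha:t_j\mapsto\xi^{\alpha_j}t_j$. Thus $\pi^*\pi_*G=\bigoplus\OO_Y(b_l)$ is filtered by the semistable bundles $\tau_\alpha^*G(-|\alpha|)$, and the assertion follows.
\end{proof}

\begin{proposition}\label{prop:extension}
Fix $r$ and $\delta_0$, and let $X$ be a marked surface. Every $\mu$-semistable bundle $E$ on $X$ of rank $r$ with $\delta(E)\leq\delta_0$ is isomorphic to $F_X$, where $F$ is a $\mu$-semistable reflexive sheaf on $\PP^n$ of the same rank and slope and $\delta(F)\leq\delta_0$.
\end{proposition}
\begin{proof}
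Twist so that $0\leq\mu=\mu(E)<1$. In this proof, $C$ denotes various constants depending only on $n$, $r$ and $\delta_0$. Put
\[
k=\Big\lfloor \frac d{3r}\Big\rfloor,\qquad w_j=\binom{j+n-3}{n-3},\qquad \psi_\pm(y)=\tfrac12\max\{\pm(y+\tfrac32),0\}^2.
\]
For $j<d$, there are $w_j$ elements $\alpha\in I$ with $|\alpha|=j$.

\emph{Step 1: $E(k)$ has many sections.} The marking imposes no condition on the restriction of $f$ to a hyperplane missing the marked points. So Lemma \ref{lem:curve} applies to a very general hyperplane section $Y$ of $X$ and to $G=E|_Y$. By Grauert--M\"ulich, $|\nu_i-\mu|\leq r$. Since $\sum\nu_i=r\mu$ and $0\leq\psi_-''\leq1$, we get
\begin{align*}
h^2(E(k))&\leq\sum_{j>k}h^1(G(j))=\sum_lh^2(\OO_{\PP^2}(b_l+k))\leq\sum_l\psi_-(b_l+k)\\
&\leq r\sum_{\alpha\in I}\psi_-(\mu+k-|\alpha|)+CD.
\end{align*}
The Hilbert polynomial of $X$ is $\sum_\alpha\binom{y-|\alpha|+2}{2}$, so Riemann--Roch gives
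\[
\chi(E(k))=r\sum_{\alpha\in I}(\psi_++\psi_-)(\mu+k-|\alpha|)-\Big(\frac r8+\frac{\delta(E)}2\Big)D.
\]
Therefore
\begin{equation}\label{eq:sections}
h^0(E(k))\geq r\sum_{j=0}^kw_j\psi_+(\mu+k-j)-CD>0.
\end{equation}

\emph{Step 2: construction of $F$.} Let $\Gamma=H^0(E(k))$. It generates a subsheaf $E'\subset E(k)$, of rank $\rho$ and first Chern class $mH$, say. By semistability, $2m\leq 2r(k+1)<d$. Outside a finite set, $E'$ defines a map from $X$ to the Grassmannian of rank $\rho$ quotients of $\Gamma$. Its Pl\"ucker coordinates lift uniquely to $R_m$, and the lifts satisfy the Pl\"ucker relations because $2m<d$. Their common zero locus $Z$ meets $X$ in a finite set, so it has codimension at least $2$. Pull back the universal quotient to $\PP^n\setminus Z$ and extend it to a reflexive sheaf $F(k)$. Then $F(k)$ agrees with $E'$ on $X$ outside a finite set, and $\Gamma\subset H^0(F(k))$.

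A subsheaf of $F$ of rank $s$ and degree $e\geq0$ gives a nonzero, pointwise decomposable section of $(\bigwedge^sF)(-e)$ outside $Z$. Wedging it with $\rho-s$ elements of $\Gamma$ gives forms of degree $m-sk-e<d$, not all zero. So the section does not vanish identically on $X$, and it defines a subsheaf of $E$ of rank $s$ and slope at least $e/s$. Hence all subsheaves of $F$ have slope at most $\mu$.

\emph{Step 3: $F$ is bounded.} Let $\Pi$ be a general plane and put
\[
e(i)=r\psi_+(\mu+i)-h^0(F|_\Pi(i)).
\]
Let $(a_l)$ be the generic splitting type of $F$. Grauert--M\"ulich, applied to the Harder--Narasimhan factors, gives $a_l\leq\mu+r$. Repeated restriction to hyperplanes gives
\[
h^0(F(k))\leq\sum_{j\geq0}w_jh^0(F|_\Pi(k-j)),\qquad h^0(F|_\Pi(i))\leq\sum_lh^0(\OO_\Pi(a_l+i)).
\]
The terms with $j>k$ contribute at most $CD$. By \eqref{eq:sections},
\begin{equation}\label{eq:e}
\sum_{j=0}^kw_je(k-j)\leq CD.
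\end{equation}

Put $\beta=\delta(F)/2$ if $F$ has rank $r$ and slope $\mu$, and $\beta=\infty$ otherwise. We claim that
\begin{equation}\label{eq:claim}
e(i)\geq\min\{i,\beta\}-C\quad\text{for all }i\geq0.
\end{equation}
If $\rho<r$, the bound on $h^0(F|_\Pi(i))$ gives $e(i)\geq i^2/2-Ci-C$. If $\rho=r$ and $\sum a_l\leq r\mu-1$, increase the $a_l$, keeping them at most $\mu+r$, until their sum is $r\mu-1$. They are then bounded, and the same bound gives $e(i)\geq i-C$. In the remaining case the $a_l$ are bounded, so $F$ is $i_0$-regular on a general line for some $0\leq i_0\leq C$. For $i\leq i_0$ we have $e(i)\geq-C$. For $i\geq i_0$ we have $H^2(F|_\Pi(i))=0$, so
\[
e(i)=\tfrac r8+\beta-h^1(F|_\Pi(i)).
\]
In this range $h^1(F|_\Pi(i))$ decreases strictly until it vanishes \cite[Lecture 14]{Mumford}. This proves \eqref{eq:claim}.

We have $\beta\geq 0$ by Bogomolov's inequality. Also $\sum_{j\leq k}w_j\leq D$ and $\sum_{j\leq k/2}w_j\geq D/C$. Hence \eqref{eq:e} and \eqref{eq:claim} give $\min\{k/2,\beta\}\leq C$, and so $\beta\leq C$ for large $d$. Thus $F$ has rank $r$ and slope $\mu$, is $\mu$-semistable, and lies in a bounded family independent of $d$. It follows that $E'=E(k)$ outside a finite set, so $E\cong F_X$. By \eqref{eq:lambda}, $\delta(F)=\delta(E)+2\lambda(F)/D$. Lemma \ref{lem:lambda} bounds $\lambda(F)$ independently of $d$. Since $r\delta(F)$ is an integer, $\delta(F)\leq\delta_0$ for large $d$.
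\end{proof}

\section{Steiner sheaves}\label{sec:steiner}
In this section, we classify the sheaves on $\PP^n$ that can occur and study their restrictions to $X$. Fix $a\in\{1,2\}$ and $r>a^2$.

A \emph{Steiner matrix} is an $a\times(r+a)$ matrix $\Phi$ of linear forms whose columns are independent over $\CC$ and whose rank drops in codimension at least $3$. It defines a reflexive sheaf
\[
F_\Phi=\coker\big(\Phi^T:\OO(-1)^a\to\OO^{r+a}\big).
\]
Two matrices are \emph{equivalent} if they differ by invertible row and column operations with constant coefficients. A \emph{row} means any nontrivial linear combination of the rows. Its \emph{width} is the dimension of the span of its entries.

\subsection*{The classification}
\begin{proposition}\label{prop:classification}
Let $F$ be a $\mu$-semistable reflexive sheaf of rank $r$ on $\PP^n$ with $c_1=a$ and $\ch_2\geq-a/2$. Then $\ch_2=-a/2$, and one of the following holds.
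\begin{enumerate}
\item $F\cong F_\Phi$ for a Steiner matrix $\Phi$.
\item $(a,r)=(2,5)$ and, outside the center of a linear projection $\PP^n\dashrightarrow\PP^4$, the sheaf $F^*(1)$ is the pullback of the cokernel of a nonzero section of $\bigwedge^2(T_{\PP^4}(-1))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\mu=a/r$. Let $x$ be a general point and $\Pi$ a general plane through $x$. We will use the following observation twice.
\begin{itemize}
\item[$(\ast)$] Suppose that a subbundle of $F|_\Pi$ is given algebraically for general $\Pi$, and that its fiber at $x$ is independent of $\Pi$. These fibers define a saturated subsheaf of $F$ of the same rank and degree, so the subbundle has slope at most $\mu$.
\end{itemize}

\emph{Step 1: restriction to lines.} We use a variant of the blowup argument in \cite[\S3]{Langer}. Blow up $x$, let $q$ be the projection to $\PP^{n-1}$, and let $h$ be the class of $q^*\OO(1)$. We still write $F$ for its pullback. Consider the saturated filtration of $F$ that induces the Harder--Narasimhan filtration on the generic fiber of $q$. Say that its $i$th factor restricts to $\OO(a_i)^{r_i}$, where $a_1>a_2>\cdots$, and has first Chern class $r_ia_iH+b_ih$. Semistability gives
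\[
\sum_{i\leq j}\big(r_i(a_i-\mu)+b_i\big)\leq0
\]
for all $j$, with equality for the last. Summation by parts gives $\sum a_i(r_i(a_i-\mu)+b_i)\leq0$.

On the strict transform of $\Pi$, the $i$th factor is $\cG_i(a_iH)$, where $\cG_i$ is torsion-free and trivial on the general fiber. By Riemann--Roch,
\[
\ch_2(\cG_i)=\chi(\cG_i(-H))=-\len R^1q_*\cG_i(-H)\leq0.
\]
If equality holds, then $\cG_i$ is trivial on every fiber and is a pullback by $q$. We obtain
\[
-\frac a2\leq\ch_2(F)\leq\sum\Big(\frac{r_ia_i^2}2+a_ib_i\Big)\leq\frac{a^2}r-\frac12\sum r_ia_i^2.
\]
Hence $\sum r_ia_i(a_i-1)\leq2a^2/r<2$, and the generic splitting type is $\OO(1)^a\oplus\OO^{r-a}$. Now $a+b_1\leq a\mu<1$ gives $b_1\leq-a$, while $-a/2\leq\ch_2(F)\leq a/2+b_1$. So $b_1=-a$, $\ch_2(F)=-a/2$, and both $\cG_i$ are pullbacks.

\emph{Step 2: restriction to planes.} The sheaf $\cP=q_*F(-H)$ has rank $a$ and degree $-a$. A nonzero map $\OO(e)\to\cP$ gives a nonzero map $\OO(e+1)\to F$ on $\PP^n$, so $e\leq-1$. Thus $\cP$ is $\mu$-semistable, and Grauert--M\"ulich gives $\cG_1=q^*\OO(-1)^a$. It follows that $F|_\Pi(-1)$ has no cohomology. Also $H^2(F|_\Pi(-2))=0$ by Serre duality and the splitting type. So $F|_\Pi$ is $0$-regular, with a resolution
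\[
0\to\OO(-1)^a\to\OO^{r+a}\to F|_\Pi\to0.
\]
We claim that the associated linear map $\CC^a\te\CC^3\to\CC^{r+a}$ is injective, so that
\begin{equation}\label{eq:plane}
F|_\Pi\cong T_\Pi(-1)^a\oplus\OO^{r-2a}.
\end{equation}
For $a=1$, this holds because $F|_\Pi$ is locally free. If it fails for $a=2$, then $F|_\Pi$ is the sum of a trivial bundle and a bundle $F'$ of degree $2$ and rank at most $3$. For a general line $L$ through $x$, let $\cP_L\subset F(x)$ be the fiber of $\OO(1)^2\subset F|_L$. If $L\subset\Pi$, then $\cP_L\subset F'(x)$. Hence any two general members of the family of projective lines $\PP(\cP_L)$ meet. They have no common point, even as $L$ varies in $\Pi$, because $\cP$ is $\OO(-1)^2$ on this pencil. So they all lie in one plane, which must be $\PP(F'(x))$. This contradicts $(\ast)$, since $2/3>\mu$.

\emph{Step 3: lifting sections.} Choose a general flag of linear spaces $\Pi=\Pi_2\subset\Pi_3\subset\cdots$. Let $F_i$ and $G_i$ be the restrictions of $F$ and $G=F^*$ to $\Pi_i$. They are reflexive, so their very negative twists have no $H^1$. By \eqref{eq:plane}, $H^1(F_2(j))=0$ for $j\neq-2$ and $H^1(G_2(j))=0$ for $j\neq-1$. The restriction sequences then show that $H^1(F_i(j))=0$ for $j<-2$, that $H^1(G_i(j))=0$ for $j<-1$, and that restriction is injective on $H^1(F_i(-2))$ and $H^1(G_i(-1))$. The subspaces
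\[
U=H^1(F_3(-2))\subset H^1(F_2(-2)),\qquad U'=H^1(G_3(-1))\subset H^1(G_2(-1))
\]
are orthogonal under Serre duality on $\Pi$, because $H^2(\OO_{\Pi_3}(-3))=0$.

If $U=0$, then $H^1(F_i(j))=0$ for all $j$ and all $i\geq3$. Hence the modules of twisted sections of $F$ and $F_2$ have the same graded Betti numbers. Since $F$ is reflexive and $H^0(F^*)=0$, we are in case (1).

Suppose that $U\neq0$. If $r=2$, then $G=F(-1)$ and $U'=U$, contradicting orthogonality. So $\mu<1/2$. Form the universal extension
\[
0\to F_3\to\widetilde F\to U\te\OO(2)\to0.
\]
Then $H^0(\widetilde F(-2))=H^1(\widetilde F(-2))=0$, so $H^0(\widetilde F(-1))=H^0(\widetilde F|_\Pi(-1))$. Intersect $F_3$ with the image of $H^0(\widetilde F(-1))\te\OO(1)\to\widetilde F$. The resulting subsheaf depends only on $\Pi_3$. By the Euler sequence, it restricts to the subbundle $U\te T_\Pi(-1)$ of $F|_\Pi$, which has slope $1/2$. If $U$ were independent of the general $\Pi_3\supset\Pi$, then the fiber of this subbundle at $x$ would be the same for two general planes sharing a line through $x$. It would then be the same for all general planes through $x$, contradicting $(\ast)$. Therefore $U$ varies with $\Pi_3$. In particular, $a=2$, $\dim U=1$ and $\dim U'\leq1$.

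\emph{Step 4: the exceptional case.} The space $H^1(G_4(-1))$ is orthogonal to the lines $U$ given by two general choices of $\Pi_3\subset\Pi_4$, so it vanishes. Hence $H^1(G_i(-1))=0$ for $i\geq4$, and $H^0(G_3)$ is a quotient of $H^0(G)=0$. The sequence
\[
0\to H^0(G_2)=\CC^{r-4}\to U'\to H^1(G_3)\to0
\]
shows that $r=5$ and $H^1(G_3)=0$. Thus $H^1(G_3(j))=0$ for $j\neq-1$, and $H^1(G_i(j))=0$ for all $j$ and all $i\geq4$. So $G$ and $G_3$ have the same graded Betti numbers. Restriction to $\Pi$ gives $H^2(G_3(-1))=H^3(G_3(-2))=0$, so $G_3(1)$ is $0$-regular. As $H^0(G_3)=0$, its resolution is linear of length at most $2$, and the rank, $c_1$ and $\ch_2$ determine the terms:
\[
0\to\OO(-2)\to\OO(-1)^5\to\OO^9\to G(1)\to0.
\]

Let $V$ be the span of the entries of the first map. Since $G$ is reflexive, $\dim V\geq4$. Linear syzygies of $V$ are Koszul, so the second map restricted to $V^*\te\OO(-1)$ factors through a nonzero linear map $\kappa:\bigwedge^2V^*\to\CC^9$. We get a nonzero map from $\coker(V^*\te\OO(-1)\to\bigwedge^2V^*\te\OO)$ to $G(1)$. If $\dim V=4$, its source restricts on $\Pi_3$ to the stable bundle $\Omega(2)$ of slope $2/3$. This is impossible, since $G(1)$ is $\mu$-semistable of slope $3/5$. So $\dim V=5$. Finally, $\kappa$ is surjective because $G(1)$ has no trivial quotient, and we are in case (2).
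\end{proof}

\begin{corollary}\label{cor:all}
Let $X$ be a marked surface and let $E$ be a semistable sheaf on $X$ with rank $r$, $c_1=aH$ and $c_2=\binom{a+1}2H^2-\ell$, where $\ell\geq0$. Then $E^{**}\cong F_X$ for a sheaf $F$ as in Proposition \ref{prop:classification}, and $\lambda(F)=\ell+\len(E^{**}/E)$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:extension} to $E^{**}$ with $\delta_0=a+a^2/r$, and use \eqref{eq:lambda}.
\end{proof}

\subsection*{Restriction to a marked surface}
For a Steiner matrix $\Phi$, put $E_\Phi=(F_\Phi)_X$. There is an exact sequence
\[
0\to E_\Phi^*\to\OO_X^{r+a}\stackrel{\Phi}{\longrightarrow}\OO_X(1)^a\to\cT_\Phi\to0.
\]
By \eqref{eq:local}, $\lambda_p(F_\Phi)=\len_p\cT_\Phi$. By Lemma \ref{lem:lambda}, the length of $\cT_\Phi$ is bounded independently of $d$.

\begin{lemma}\label{lem:rows}
Let $A$ be an Artin ring, and let $z,z'$ be rows of linear forms with coefficients in $A$ such that $z_iz_j'=z_jz_i'$ for all $i,j$. If the reduction of $z$ has width at least $2$, then $z'=ez$ for some $e\in A$. In particular, a complex two-row matrix of linear forms with at least three independent columns and vanishing $2\times2$ minors has a zero row.
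\end{lemma}
\begin{proof}
We may assume that $z_1,z_2$ are part of a coordinate system. Then $z_1z_2'=z_2z_1'$ gives $z_1'=ez_1$, and $z_1(z_j'-ez_j)=0$ for all $j$. Three independent columns force one of the two rows to have width at least $2$.
\end{proof}

\begin{proposition}\label{prop:bundle}
Let $\Phi$ be a Steiner matrix and $X$ a marked surface.
\begin{enumerate}
\item The bundle $E_\Phi$ is $\mu$-stable if $a=1$, or if $a=2$ and every row has width at least $r-1$.
\item We have $H^0(E_\Phi)=\CC^{r+a}$. We have $H^1(E_\Phi)=0$ if $\Phi$ drops rank in codimension at least $4$, or if $r=2$ and every quadric containing the scheme $X\cap\VV(\Phi)$ contains $\VV(\Phi)$.
\item The bundle $E_\Phi$ determines $\Phi$ up to equivalence. If $H^1(E_\Phi)=0$, then over any Artin ring $A$ the isomorphism classes of deformations of $E_\Phi$ correspond bijectively to the equivalence classes of deformations $\Phi_A$ of $\Phi$ for which $\cT_{\Phi_A}$ is flat over $A$.
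\end{enumerate}
\end{proposition}
\begin{proof}
Let $K\subset E_\Phi^*$ be a saturated subsheaf of rank $0<\rho<r$ and slope at least $-a/r$, and write $c_1(K)=-eH$. It defines a rational map from $X$ to $G(\rho,r+a)$ with Pl\"ucker coordinates of degree $e$, where $0\leq e<a$. If $e=0$, then $K$ is trivial, contradicting the independence of the columns. So $a=2$, $e=1$ and $\rho\geq r/2>2$. Since $X$ lies on no quadric, the image lies in a linear space contained in the Grassmannian. Hence the general fibers of $K$ either contain a fixed subspace of dimension $\rho-1$ or lie in a fixed subspace of dimension $\rho+1$. The first case again contradicts the independence of the columns. In the second case, $\rho+1$ independent columns have rank at most $1$ on $X$, so their minors vanish identically. By Lemma \ref{lem:rows}, some row has width at most $r+1-\rho<r-1$. This proves (1).

Complete $\Phi:L_1\to L_0$ to a minimal graded free resolution $L_\bullet$ of its cokernel over $R$. Its twists are bounded in terms of $n$ and $r$, so the sections of $L_i^*$ on $X$ are its elements of degree $0$. If $\Phi$ drops rank in codimension $s$, then $L_\bullet^*$ is exact at $L_i^*$ for $i<s$. On $X$ we have $E_\Phi=\ker(L_2^*\to L_3^*)$, since both sides are reflexive and they agree outside a finite set. As $s\geq3$, this gives $H^0(E_\Phi)=\CC^{r+a}$. Let $\cN$ be the image of $L_2^*\to L_3^*$ on $X$. Then $H^1(E_\Phi)$ is the cokernel of $H^0(L_2^*)\to H^0(\cN)$. Sections of $\cN$ map to zero in $L_4^*$, so this cokernel vanishes if $s\geq4$. If $r=2$, then $L_\bullet$ is a Koszul complex and $\cN=I_{X\cap\VV(\Phi)}(2)$. This proves (2).

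Let $\cM$ be the cokernel of $E_\Phi^*\to H^0(E_\Phi)^*\te\OO_X$. It has finite colength in $\OO_X(1)^a$, so $\Hom(\cM,\OO_X(1))=\CC^a$ and we recover $\Phi$. For $d\gg0$ the map $H^0(\omega_X)^a\to H^0(\cT_\Phi\te\omega_X(-1))$ is surjective, so $\Ext^1(\cM,\OO_X(1))=0$ by Serre duality.

Now suppose that $H^1(E_\Phi)=0$ and let $\cE$ be a deformation over $A$. Then $H^0(\cE)$ is free and lifts $H^0(E_\Phi)$. The map $\cE^*\to H^0(\cE)^*\te\OO$ is injective on the closed fiber, so its cokernel $\cM_A$ is flat. By the vanishing of $\Ext^1$, the module $\Hom(\cM_A,\OO(1))$ is free and lifts $\Hom(\cM,\OO_X(1))$. The resulting map $\cM_A\to\OO(1)^a$ is again injective on the closed fiber, so it has flat cokernel. This produces $\Phi_A$. Conversely, if $\cT_{\Phi_A}$ is flat, then $(\ker\Phi_A)^*$ is a deformation of $E_\Phi$. The two constructions are inverse to each other by Nakayama's lemma.
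\end{proof}

\section{The construction}\label{sec:construction}
In this section, we build the surface from $S$ and prove the main theorem. We take $a=2$ and $r\geq5$.

Embed $S$ in the projective space $\PP W$ of lines in a vector space $W$ so that it is cut out, as a scheme, by quadrics. Let $Q\subset W\te W$ be the space of symmetric tensors annihilated by these quadrics. For an Artin ring $A$ and $\sigma\in W\te A$ with nonzero reduction, we have
\[
[\sigma]\in S(A)\iff\sigma\te\sigma\in Q\te A.
\]

\subsection*{The matrices}
Choose vector spaces $V_0$ and $W_0$ of dimensions $3$ and $r-2$. Put
\[
B=W_0\oplus W,\qquad P=(W_0\te W)\oplus Q\subset B\te W.
\]
Let $\PP^n$ be the projective space whose linear forms are $R_1=V_0\oplus P\oplus B$, and let $\Lambda=\VV(B)$. For $b\in B^*$ and $t\in W^*$, consider the functional
\[
(x,y,z)\longmapsto y(b,t)+z(b)
\]
on $R_1$. Let $\Theta\subset\PP^n$ be the closure of the points obtained in this way. It is irreducible and spans $\VV(V_0)$.

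For $[\sigma]\in S$, let $\Phi_\sigma$ be a $2\times(r+2)$ matrix whose columns are a basis for the space of vectors
\[
\begin{pmatrix}z\\x+z\te\sigma\end{pmatrix},\qquad x\in V_0,\quad z\in W_0\oplus\CC\sigma.
\]
Here $z\te\sigma\in P$ is a linear form. The definition works for families, and rescaling $\sigma$ gives an equivalent matrix. The first row vanishes on $\Lambda$. At the point of $\Theta$ given by $(b,t)$, the second row is $\sigma(t)$ times the first. So the $2\times2$ minors vanish on $\Lambda$ and $\Theta$.

The first row has width $r-1\geq4$, and every row not proportional to it has width $r+2$. The degeneracy locus is the union of the zero loci of the rows, so it has codimension at least $4$. Thus $\Phi_\sigma$ is a Steiner matrix.

\begin{lemma}\label{lem:matrices}
Let $\Phi$ be a $2\times(r+2)$ matrix of linear forms over an Artin ring $A$. Suppose that its reduction has independent columns and that all rows of the reduction have width at least $4$. If the minors of $\Phi$ vanish on $\Lambda$ and $\Theta$, then $\Phi$ is equivalent to $\Phi_\sigma$ for a unique $[\sigma]\in S(A)$.
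\end{lemma}
\begin{proof}
Some row of the reduction has width at least $2$ after restriction to $\Lambda$. Otherwise, after column operations, $r$ independent columns would have entries in $B$. Their minors vanish on $\Theta$, hence identically, and Lemma \ref{lem:rows} would give a row of width at most $2$.

By Lemma \ref{lem:rows} applied on $\Lambda$, we may therefore assume that the first row $z$ has entries in $B\te A$. Write the second row as $x+y+z'$ according to the decomposition of $R_1$. Vanishing on $\Theta$ means that
\[
z_i\big(y_j(t)+z_j'\big)=z_j\big(y_i(t)+z_i'\big)\quad\text{for all }t\in W^*,
\]
where $y_j(t)\in B\te A$ is the contraction. By Lemma \ref{lem:rows}, $z'$ is a multiple of $z$, and $y=z\te\sigma$ for some $\sigma\in W\te A$. A row operation makes $z'=0$. The second row has width greater than $\dim V_0$, so $\sigma$ has nonzero reduction.

Let $\tau_i$ be the $W$-component of $z_i$. The tensor $\tau_i\te\sigma$ lies in $Q\te A$. It is therefore symmetric, and $\tau_i=e_i\sigma$ for some $e_i\in A$. There are $r+2$ independent columns, so some $e_i$ is a unit. Hence $\sigma\te\sigma\in Q\te A$ and $\Phi$ is equivalent to $\Phi_\sigma$. The row vanishing on $\Lambda$ is unique up to a unit, so $\sigma$ is too.
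\end{proof}

We also need a local computation. Let $\Phi$ be a Steiner matrix whose rows all have width at least $4$, and let $\Delta$ be the vector of its $2\times2$ minors. Suppose that $\Phi(p)$ has rank $1$. Near $p$, the cokernel of $\Phi$ is the structure sheaf of $\VV(\Delta)$. We may assume that the only nonzero entry of $\Phi(p)$ is in position $(2,1)$. The minors containing the first column then have linear parts proportional to $\Phi_{1i}$, $i\geq2$. Hence
\begin{equation}\label{eq:rank}
\rk d\Delta_p\geq3.
\end{equation}
In particular, $\len_p\cT_\Phi=1$ for a surface through $p$ with general tangent plane.

\subsection*{The surfaces}
Choose integers $N\gg m\gg0$. Mark $N$ general jets at points of $\Theta$ and $m$ general jets at points of $\Lambda$, and let $X$ be a marked surface. The linear spaces $\VV(V_0)$ and $\VV(W_0)$ have codimension at least $3$. By Proposition \ref{prop:surface} and the generality of the jets, the schemes $X\cap\VV(V_0)$ and $X\cap\VV(W_0)$ are the reduced sets of marked points on $\Theta$ and on $\Lambda$, respectively. Put
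\[
\ell=N+m,\qquad c=3H^2-\ell.
\]

\subsection*{The bundles}
\begin{proposition}\label{prop:family}
The bundles $E_\sigma=E_{\Phi_\sigma}$ are $\mu$-stable, satisfy $H^1(E_\sigma)=0$, and define a morphism $S\to M_X(r,2H,c)$.
\end{proposition}
\begin{proof}
The first two assertions follow from Proposition \ref{prop:bundle}. Let $\sigma$ generate $\OO(-1)$ over an open set $S'\subset S$, and let $\cT$ be the cokernel of $\Phi_\sigma$ on $X\times S'$. At an unmarked point, neither $V_0$ nor $W_0$ vanishes, so $\cT=0$ there. At a marked point $p\in\Lambda$, some element of $V_0$ is a unit, so $\cT$ is cyclic and killed by $W_0$. At a marked point $p\in\Theta$, some element of $W_0$ is a unit, so $\cT$ is cyclic and killed by $V_0$. In both cases $\cT$ is a quotient of $\OO_{\{p\}\times S'}$, and equality holds because the minors vanish on $\{p\}\times S'$. Thus $\cT$ is flat of length $\ell$, and the $E_\sigma$ form a flat family with $c_2=c$. The resulting morphisms agree on overlaps.
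\end{proof}

\begin{theorem}\label{thm:main}
The morphism $S\to M_X(r,2H,c)$ is an isomorphism. In particular, for every $r\geq5$, every nonempty projective scheme is a moduli space of semistable sheaves of rank $r$ on a smooth complete intersection surface of Picard rank one, and all these sheaves are $\mu$-stable bundles.
\end{theorem}
\begin{proof}
\emph{Closed points.} Let $E$ be a semistable sheaf with these invariants. By Corollary \ref{cor:all}, $E^{**}\cong F_X$ with $F$ as in Proposition \ref{prop:classification} and $\lambda(F)\geq N+m$. These sheaves and their duals form a bounded family. Let $C$ denote various constants independent of $F$, $m$, $N$ and $d$. By Lemma \ref{lem:general}, each genericity condition below fails for at most $C$ of the marked jets. By Lemma \ref{lem:lambda}, these jets and the unmarked points contribute at most $C$ to $\lambda$.

If $\Theta\not\subset\Sing F$, then $F$ is locally free at a general point of $\Theta$, and $\lambda(F)\leq Cm+C<N+m$. Hence $\Theta\subset\Sing F$.

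Suppose that $F$ is in case (2) of Proposition \ref{prop:classification}. A nonzero section of $\bigwedge^2(T_{\PP^4}(-1))$ vanishes nowhere or on a reduced line. Since $\Theta$ spans $\VV(V_0)$, the section vanishes on a line, and the cone over this line is $\VV(V_0)=\Sing F$. Applying \eqref{eq:local} to $F^*$ gives $\lambda_p(F^*)=1$ at the marked points of $\Theta$ outside the center of projection. Since $\Lambda\not\subset\Sing F$, we get $\lambda(F)=\lambda(F^*)\leq N+C<N+m$, a contradiction.

So $F=F_\Phi$. A row of width at most $3$ would vanish on $r-1$ independent combinations of the columns. The kernel of $\Phi$ on these would be a subsheaf of $F^*$ of rank $r-2$ and degree at least $-1$, contradicting semistability since $r>4$. Thus all rows have width at least $4$. In particular, $\Phi$ does not vanish on $\Theta$, so it has generic rank $1$ there. By \eqref{eq:rank}, the marked points of $\Theta$ contribute at most $N+C$ to $\lambda(F)$. Since $m>C$, we must have $\Lambda\subset\Sing F$. By Lemma \ref{lem:matrices}, $\Phi$ is equivalent to some $\Phi_\sigma$. Then $\lambda(F)=\ell$, so $E=E^{**}\cong E_\sigma$.

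\emph{Artin rings.} By Proposition \ref{prop:bundle}(3) and Lemma \ref{lem:matrices}, it remains to prove the following statement. If $\Phi_A$ is a deformation of $\Phi_\sigma$ over $A$ with $\cT_{\Phi_A}$ flat, then its vector of minors $\Delta_A$ vanishes on $Z=\Theta$ and on $Z=\Lambda$.

We use induction on the length of $A$. Let $\epsilon\neq0$ be an element of the maximal ideal that is annihilated by the maximal ideal. By induction, $\Delta_A|_Z=\epsilon\,o|_Z$ for a vector $o$ of complex quadrics. Let $\Delta$ be the vector of minors of $\Phi_\sigma$, and let $p\in Z$ be a marked point. Near $p$, the sheaf $\cT_{\Phi_A}$ is flat of length one, so $\Delta_A$ cuts out an $A$-point of $X$. Modulo $\epsilon$ this point is $p$, so it equals $p+\epsilon\tau$ for some $\tau\in T_pX$. Evaluating $\Delta_A$ on it gives $o(p)+d\Delta_p(\tau)=0$. Therefore
\begin{equation}\label{eq:tangent}
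o(p)\in d\Delta_p(T_pX)
\end{equation}
at every marked point of $Z$. If $o|_Z\neq0$, then \eqref{eq:rank} shows that \eqref{eq:tangent} fails for a general point of $Z$ with a general tangent plane. Lemma \ref{lem:general}, applied to the family of all such pairs $(\sigma,o)$, shows that \eqref{eq:tangent} holds at no more than $C$ marked points of $Z$. Since $m,N>C$, we conclude that $o|_Z=0$.

Hence $S\to M_X(r,2H,c)$ is bijective on $A$-points for every Artin ring $A$, and it is an isomorphism.
\end{proof}

\section{Bundles of small rank}\label{sec:small}
In this section, we treat $c_1=H$ in every rank $r\geq2$. We then explain why Theorem \ref{thm:main} should fail for $r\leq3$.

\begin{theorem}\label{thm:small}
Let $S$ be a nonempty projective scheme, $S_0\subset S$ a finite set of closed points and $r\geq2$. There are a marked surface $X$ and an integer $c$ such that $M=M_X(r,H,c)$ has the following properties.
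\begin{enumerate}
\item The locus of vector bundles in $M$ is isomorphic to a dense open subscheme of $S$ containing $S_0$.
\item The connected components of $M$ are in bijection with those of $S$.
\item If $S$ is finite, then $M\cong S$.
\end{enumerate}
\end{theorem}
\begin{proof}
Enlarge $S_0$ so that every open set containing it is dense. Let $Q\subset W\te W$ be as in \S\ref{sec:construction}. The Veronese map identifies $S$ with the scheme of rank one tensors $z$ in $\PP Q$. This scheme is defined by the quadrics
\begin{equation}\label{eq:veronese}
z(\alpha,\alpha)z(\beta,\beta)-z(\alpha,\beta)^2,\qquad\alpha,\beta\in W^*.
\end{equation}
This time take $\dim W_0=r$, $B=W_0\oplus Q$ and $R_1=B\oplus\langle y_0,y_1,y_2\rangle$, so that $\Lambda=\VV(B)$ is a plane. We use $a=1$. A Steiner matrix up to equivalence is then a point $V$ of the Grassmannian $\GG=G(r+1,R_1)$. We write $E_V$ for its bundle and $\lambda(V)$ for the length of $X\cap\VV(V)$. Embed $\PP Q$ in $\GG$ by $[z]\mapsto W_0\oplus\CC z$.

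Let $p\in\Lambda$ be a point with $y_0\neq0$, and let $u,v$ be affine coordinates on $\Lambda$ centered at $p$. A linear map $\gamma$ from $B$ to the ideal $\fm=(u,v)$ defines a jet, namely that of the graph $\{w/y_0=\gamma(w):w\in B\}$. For any $w\in R_1$, write $\gamma(w)$ for the restriction of $w/y_0$ to this graph. All the quotient rings of length at most $6$ considered below are killed by $\fm^6$, so they depend only on the jet.

\emph{Jets of type I.} Take $\gamma=\gamma_1+\gamma_3$, where $\gamma_i$ has homogeneous values of degree $i$ and $\gamma_1(W_0)=0$. Fix $V\in\GG$. If $V\notin\PP Q$, then either $V\not\subset B$ or the image of $V$ in $Q$ has dimension at least $2$. So a general jet of this type meets $\VV(V)$ in length at most $1$. If $V=W_0\oplus\CC z$, then the intersection has ideal $J=(\gamma_1(z))+\fm^3$ and length $3$. In this case we need two further facts.

(a) Let $\theta:V\to R_1/V$ be a tangent vector to $\GG$ that is not tangent to $\PP Q$. For a general jet of type I, the induced first-order deformation of the intersection is not flat. Indeed, nonflatness means that it has length less than $6$, which is an open condition, so one example suffices. If $\theta(w)\neq0$ for some $w\in W_0$, take $p$ and $\gamma$ general subject to $\gamma(w)=0$. The intersection still has ideal $J$ because $r\geq2$. The deformed ideal contains $\epsilon\gamma(\theta w)$, and $\gamma(\theta w)\notin J$. Otherwise $\theta(W_0)=0$ and $\theta(z)\notin B/V$. Take $p$ general, $\gamma(z)=v$ and $\gamma(W_0)=\langle u^3,u^2v\rangle$. Then the deformed ideal contains $\epsilon u^2$, and $u^2\notin J$.

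(b) A quadric that does not contain $\VV(V)$ does not contain the intersection for a general jet of type I. Indeed, the intersection is a length $3$ subscheme of a line, and these lines cover a dense subset of $\VV(V)$ as $p$ and $\gamma_1$ vary.

\emph{Jets of type II.} Fix a surjection $\gamma:W_0\to\langle u^3,v^3\rangle$. For $\alpha,\beta\in W^*$ and $z\in Q$, put
\[
\gamma(z)=z(\alpha,\alpha)u^2+z(\alpha,\beta)uv+z(\beta,\beta)v^2.
\]
The ring $\CC[u,v]/(u^3,v^3)$ has Hilbert function $1,2,3,2,1$. Multiplication by $\gamma(z)$ from degree $1$ to degree $3$ has determinant \eqref{eq:veronese}, up to sign. If $\gamma(z)\neq0$, the quotient by $\gamma(z)$ therefore has length $6$ when \eqref{eq:veronese} vanishes, and length $5$ otherwise. If $z$ is deformed over an Artin ring, a quotient of length $6$ deforms flatly exactly when \eqref{eq:veronese} continues to vanish.

\emph{Closed points.} Mark $N$ general jets of type I and $m$ general jets of type II, with $N\gg m\gg0$. Let $X$ be a marked surface, and put $\ell=3N+6m$ and $c=H^2-\ell$. By Lemmas \ref{lem:general} and \ref{lem:lambda}, there is a constant $C$ independent of $m$ and $N$ with
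\[
\lambda(V)\leq N+Cm+C\ \text{ if }V\notin\PP Q,\qquad\lambda(V)\leq3N+5m+C\ \text{ if }V\in\PP Q\setminus S.
\]
Both bounds are less than $\ell$. For $V\in S$, semicontinuity shows that the local lengths are at least $3$ and $6$ at the two types of marked points. So $\lambda(V)\geq\ell$, with equality on an open set $U\subset S$. This set contains $S_0$, by the generality of the jets and Proposition \ref{prop:surface}(2) with $T=S_0$.

By Corollary \ref{cor:all} and Proposition \ref{prop:bundle}, the points of $M$ are the subsheaves of colength $\lambda(V)-\ell$ in the bundles $E_V$ with $V\in S$. In particular, the vector bundles in $M$ are the $E_V$ with $V\in U$.

\emph{Artin rings.} Let $V\in U$. By (b), Lemma \ref{lem:general} and Proposition \ref{prop:bundle}(2), $H^1(E_V)=0$. By Proposition \ref{prop:bundle}(3), we must identify the deformations $V_A$ for which $X\cap\VV(V_A)$ is flat.

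Flatness at the points of type I defines a closed subscheme of the formal neighborhood of $V$ in $\GG$. It contains the germ of $\PP Q$: for $V_A=(W_0\te A)\oplus Az$, the equation $z=0$ defines a smooth curve over $A$ through $p$, on which $W_0$ generates the cube of the ideal of $p$. By (a) and Lemma \ref{lem:general}, this subscheme has the same tangent space as $\PP Q$. Since $\PP Q$ is smooth, they are equal. On $\PP Q$, flatness at the points of type II is the vanishing of $m$ general quadrics \eqref{eq:veronese}, and these define $S$. Thus $X\cap\VV(V_A)$ is flat if and only if $V_A\in U(A)$. Hence the $E_V$ form a flat family over $U$, and the resulting morphism to the locus of bundles in $M$ is bijective on $A$-points. This proves (1). If $S$ is finite, then $U=S$, and (3) follows.

\emph{Connected components.} The bundle $E_V$ is the kernel of the Koszul map $\bigwedge^2V^*\te\OO_X(1)\to\bigwedge^3V^*\te\OO_X(2)$. \'Etale locally on $M$, choose a universal sheaf and present it by sums of line bundles $\OO_X(j)$. This expresses $\Hom(E,E_V)$ as the fiberwise kernel of a map of vector bundles. So the set of $(E,V)\in M\times S$ with $\Hom(E,E_V)\neq0$ is closed. By stability, it is the graph of the map that sends $E$ to the point $V$ with $E^{**}\cong E_V$. Since $M$ and $S$ are projective, this map is continuous and closed. Its fibers are images of Quot schemes of finite length quotients of bundles on $X$, which are nonempty and irreducible \cite{EL}. This proves (2).
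\end{proof}

Hartshorne's conjecture on complete intersections \cite{Hartshorne} predicts that every bundle of rank at most $3$ on $\PP^k$ splits when $k$ is large.

\begin{proposition}\label{prop:obstruction}
Let $r\in\{2,3\}$ and $k>r$, and suppose that every bundle of rank at most $r$ on $\PP^k$ splits. Let $X$ be a smooth complete intersection surface with $\Pic X=\ZZ H$. Then no connected component of $M_X(r,c_1,c_2)$ consisting of stable bundles is isomorphic to $S=\PP^k\times\PP^k$.
\end{proposition}
\begin{proof}
Suppose otherwise. The Brauer group of $S$ vanishes, so there is a universal bundle $\cE$ on $X\times S$. In a connected family of split bundles of rank at most $r$ on $\PP^k$, the splitting type is constant, because the Chern classes determine it. Take relative Harder--Narasimhan filtrations along the two factors of $S$ in turn. We obtain a filtration of $\cE$ with factors $E_i\boxtimes L_i$, where $E_i$ is a bundle on $X$ and $L_i$ is a line bundle on $S$.

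There are at least two factors, since the family is not constant. The $E_i$ are not all line bundles, since $H^1(\OO_X(j))=0$ and stable bundles are indecomposable. So there are exactly two factors. The extension class gives a morphism from $S$ to the open set $U\subset\PP\Ext^1(E_2,E_1)$ of stable extensions. The classifying morphism $U\to S$ is a left inverse. Hence $\Pic S=\ZZ^2$ injects into the cyclic group $\Pic U$, a contradiction.
\end{proof}

\section{Examples of moduli spaces}\label{sec:examples}
In this section, we record some special cases of the two theorems.

\begin{example}[Finite moduli spaces in rank two]
By Theorem \ref{thm:small}, for every $k\geq1$ there is a moduli space $M_X(2,H,c)$ consisting of exactly $k$ reduced points. Likewise, for every Artin ring $A$ there is a moduli space $M_X(2,H,c)$ with a single point and local ring $A$.
\end{example}

\begin{example}[Projective spaces in rank five]
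Take $S=\PP^k$ and $r=5$ in Theorem \ref{thm:main}. The triangular shape of $\Phi_\sigma$ gives $E_\sigma$ a filtration whose factors are $\OO_X$ and the two rank $2$ bundles defined by $W_0$ and $V_0$. The factors do not depend on $\sigma$; only the extension data vary. This is why a fixed rank allows complete families of any dimension without producing indecomposable bundles of small rank on $\PP^k$.
\end{example}

\begin{example}[Fundamental groups]
A finite simplicial complex determines a union of coordinate subspaces in a projective space, which has the same fundamental group by van Kampen's theorem. By Theorem \ref{thm:main}, every finitely presented group is therefore the fundamental group of a moduli space $M_X(5,2H,c)$ on a simply connected surface of Picard rank one.
\end{example}

\begin{thebibliography}{99}

\bibitem{CGGH} J. Carlson, M. Green, P. Griffiths and J. Harris, \emph{Infinitesimal variations of Hodge structure (I)}, Compositio Math. 50 (1983).

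\bibitem{CHPath} I. Coskun and J. Huizenga, \emph{The moduli spaces of sheaves on surfaces, pathologies and Brill--Noether problems}, in Geometry of Moduli, Abel Symp. 14, Springer, 2018.

\bibitem{CHBlowup} I. Coskun and J. Huizenga, \emph{Interpolation and moduli spaces of vector bundles on very general blowups of $\PP^2$}, \'Epijournal G\'eom. Alg\'ebrique 8 (2024), Article 7.

\bibitem{CHK} I. Coskun, J. Huizenga and J. Kopper, \emph{Disconnected moduli spaces of stable bundles on surfaces}, arXiv:2105.04997.

\bibitem{EL} G. Ellingsrud and M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. 37 (1999).

\bibitem{GiesekerLi} D. Gieseker and J. Li, \emph{Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Hartshorne} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).

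\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{JoshiPauly} K. Joshi and C. Pauly, \emph{Hitchin--Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves}, Adv. Math. 274 (2015).

\bibitem{Langer} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem{Lazarsfeld} R. Lazarsfeld, \emph{Lectures on linear series}, in Complex Algebraic Geometry, IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997.

\bibitem{MestranoSimpson} N. Mestrano and C. Simpson, \emph{Obstructed bundles of rank two on a quintic surface}, Internat. J. Math. 22 (2011).

\bibitem{Mumford} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Stud. 59, Princeton University Press, 1966.

\bibitem{OGrady} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. 123 (1996).

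\bibitem{OV} C. Okonek and A. Van de Ven, \emph{Stable bundles and differentiable structures on certain elliptic surfaces}, Invent. Math. 86 (1986).

\bibitem{Reineke} M. Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory 16 (2013).

\bibitem{Vakil} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\end{thebibliography}

\end{document}
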